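\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\U}{\mathsf U}\newcommand{\V}{\mathsf V}\newcommand{\W}{\mathsf W}
\newcommand{\R}{\mathsf R}\newcommand{\K}{\mathsf K}
\newcommand{\p}{\mathfrak p}\newcommand{\Q}{\mathbb Q}
\newcommand{\ep}{\epsilon}\newcommand{\hx}{\hat x}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Segre integrals over strata]{Segre integrals over the strata of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha$ be a $K$-theory class of arbitrary rank on a nonsingular projective surface. We integrate the Segre classes of $\alpha^{[n]}$ over all multiplicity strata of the Hilbert scheme of points. The generating series has one variable for each multiplicity and is governed by five algebraic functions, which we find in closed form. The stratum of distinct points gives back the top Segre integrals calculated by Marian--Oprea--Pandharipande, G\"ottsche--Mellit and Li--Liu--Shi. The five functions determine the whole Segre class of $\alpha^{[n]}$ in the Chow ring, for every surface and every rank.
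\end{abstract}
\maketitle

\section{Introduction}

\subsection{The strata of the Hilbert scheme}
Let $S$ be a nonsingular complex projective surface. A class $\alpha\in K(S)$ of rank $s\in\mathbb Z$ determines a tautological class $\alpha^{[n]}$ on each Hilbert scheme $S^{[n]}$. Throughout,
$$r=s+1,\qquad c_i=c_i(\alpha).$$
Our total Segre class is $s(\alpha^{[n]})=c((\alpha^{[n]})^\vee)^{-1}$, which agrees with $c(\alpha^{[n]})^{-1}$ in even degrees. Negative ranks account for the Chern classes of tautological bundles.

Let $\mu=(\mu_1,\dots,\mu_\ell)$ be a partition of $n$. The subschemes supported at $\ell$ distinct points with multiplicities $\mu_i$ form a stratum, whose closure
$$S^{[\mu]}\subset S^{[n]}$$
has dimension $n+\ell$. Writing $z_\mu=z_{\mu_1}\cdots z_{\mu_\ell}$, we study the series
$$\mathsf S_\alpha(z_1,z_2,\dots)=\sum_\mu\frac{z_\mu}{\mu_1\cdots\mu_\ell}\int_{S^{[\mu]}}s(\alpha^{[n]}).$$
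For an $(n-1)$-very ample line bundle, the integral counts the subschemes of type $\mu$ which fail to impose independent conditions on $2n+\ell-1$ general sections. This is the analogue for surfaces of the problem solved by de Jonqui\`eres for curves. As we recall in Section \ref{univ}, there is a factorization
\begin{equation}\label{fact}
\mathsf S_\alpha=A_0^{c_2}\cdot A_1^{c_1^2}\cdot A_2^{\chi(\mathcal O_S)}\cdot A_3^{c_1\cdot K_S}\cdot A_4^{K_S^2},
\end{equation}
with series $A_i\in\Q[[z_1,z_2,\dots]]$ depending only on $s$.

\subsection{Earlier work}
Setting $z_2=z_3=\dots=0$ leaves the series of top Segre integrals over $S^{[n]}$, for which \eqref{fact} is due to \cite{EGL}. For line bundles, this series is the subject of Lehn's conjecture \cite{L}, proved in \cite{MOP1,V,MOP2}. Marian, Oprea and Pandharipande \cite{MOP} found $A_0,A_1,A_2$ in all ranks and $A_3,A_4$ in rank $2$, and conjectured algebraicity in general. Yuan \cite{Y} settled rank $0$. G\"ottsche and Mellit \cite{GM} found $A_3$ in all ranks and conjectured a formula for $A_4$, which was recently proved by Li, Liu and Shi \cite{LLS}. Thus the one-variable series is known. It records the degree of the top Segre class.

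The other variables record the lower Segre classes. Lehn \cite{L} expressed the total Chern class of $L^{[n]}$, for a line bundle $L$, as an exponential of Nakajima operators. Boissi\`ere and Nieper-Wi\ss kirchen showed that such an expression exists in every rank, determined it for the affine plane, and tabulated its first terms in general; see \cite{BN}. Line bundles on noncompact simply connected surfaces were treated in \cite{NW}. Any single coefficient can be computed from Lehn's recursion, whose terms involving $K_S$ are made explicit in \cite{LS}. Our aim is to sum the series. We obtain finite product formulas for all five $A_i$ in all the variables.

\subsection{The series $A_0,A_1,A_2$}
Define the affine linear functions
\begin{gather*}
\U=1+\sum_{j\ge1}\binom{rj}{j}t_j,\qquad \V=1+\sum_{j\ge1}\binom{rj+1}{j}t_j,\\
\W=1+\sum_{j\ge1}(rj+1)\binom{rj}{j}t_j,
\end{gather*}
and make the change of variables
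\begin{equation}\label{change}
z_j=t_j\,\U^{rj}.
\end{equation}

\begin{theorem}\label{t1}
For every rank $s$,
$$A_0=\U^{-r}\,\V^{r-1},\qquad A_1=\U^{\frac{r-1}2}\,\V^{1-\frac r2},\qquad A_2=\U^{\frac{r^2-1}2}\,\V^{r-\frac{r^2}2}\,\W^{-\frac12}.$$
\end{theorem}

The case $t_2=t_3=\dots=0$ is Theorem 1 of \cite{MOP}. On a $K3$ surface, the answer has the shape of the classical de Jonqui\`eres formula.

\begin{corollary}\label{k3}
Let $S$ be a $K3$ surface, let $\chi=\chi(\alpha)$, and let $2d-2$ be the square of the Mukai vector of $\alpha$. Then
$$\int_{S^{[\mu]}}s(\alpha^{[n]})=\mu_1\cdots\mu_\ell\cdot[t_\mu]\ \V^{d}\,\U^{\chi-d-rn}.$$
For $d=0$, this equals
$\displaystyle\frac{\ell!}{|\Aut\mu|}\binom{\chi-rn}{\ell}\prod_{i}\mu_i\binom{r\mu_i}{\mu_i}$.
\end{corollary}

\subsection{The series $A_3,A_4$}\label{intro34}
Fix $N\geq 1$ and set $t_j=0$ for $j>N$. Since $N$ is arbitrary, no information is lost. Assume $s\ne0,-1$, and let $\sigma=\pm1$ be the sign of $s$. Put
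\begin{gather*}
B(w)=1+\sum_jt_jB_j(w),\qquad B_j(w)=\sum_{i=0}^j\binom{rj-i}{j-i}w^{-i},\\
q(\xi)=\frac{1-\xi}{1-\xi^r},\qquad p(\xi)=q(1/\xi)=\xi^sq(\xi),\qquad D(\xi)=\frac{B(p)-\xi B(q)}{1-\xi}.
\end{gather*}
The function $D$ is a Laurent polynomial in $\xi$. It is invariant under $\xi\mapsto1/\xi$ and equals $1$ at $t=0$. Hence it factors as
\begin{equation}\label{WH}
D=D_0\prod_{i=1}^m(1-\xi_i^\sigma\xi)(1-\xi_i^\sigma/\xi),
\end{equation}
where the roots $\xi_i^\sigma$ tend to $0$ with $t$. With $p_i=p(\xi_i)$ and $q_i=q(\xi_i)$, define
$$\R=\Big(\frac{D_0}{\U}\Big)^\sigma,\qquad
\mathsf P=\prod_{i}(1-rp_i)\prod_{i,j}\big(1-\xi_i^\sigma\xi_j^\sigma\big)\Big(1-\frac{p_i}{q_j}\Big)\Big(1-\frac{p_j}{q_i}\Big)\frac{\xi_i-\xi_j}{q_j-q_i}.$$
For $i=j$, the last fraction means $-1/q'(\xi_i)$. Both $\R$ and $\mathsf P$ are power series in $t$ with constant term $1$. Our main result is the following.

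\begin{theorem}\label{t2}
For every rank $s\ne0,-1$,
$$A_3^2=\frac{\R}{\U},\qquad A_4^{12}=\Big(\frac\V\U\Big)^{r(r-2)}\Big(\frac\W\U\Big)^2\,\R^{\,3-4r-|s|}\ \mathsf P^2 .$$
For $s=0$ we have $A_3=\V^{1/2}/\U$ and $A_4=1$. For $s=-1$ we have $A_3=A_4=1$.
\end{theorem}

Thus the algebraicity conjectured in \cite{MOP} holds for all strata at once.

\begin{corollary}
For every $S$, $\alpha$ and $N$, the series $\mathsf S_\alpha(z_1,\dots,z_N,0,\dots)$ is algebraic over $\Q(z_1,\dots,z_N)$.
\end{corollary}

\begin{remark}
For $s=1$, we have $q=1/(1+\xi)$, $D(1)=\W$ and $D(-1)=\U$. Theorem \ref{t2} becomes the following extension of Lehn's conjecture:
$$A_3=\frac{\sqrt{D_0}}{\U},\qquad A_4=\prod_{i\le j}(1-\xi_i\xi_j).$$
\end{remark}

\begin{remark}
For $s=-2$ and $z_1=0$, the terms of weight at most $4$ are
$$\log A_3=\tfrac12z_2-3z_3+\tfrac{29}2z_4+\tfrac{15}4z_2^2+\dots,\qquad \log A_4=z_3-8z_4-z_2^2+\dots.$$
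They agree with the computer calculation for rank $2$ Chern classes in \cite[Section 5.2]{BN}.
\end{remark}

\subsection{The total Segre class}
Chow groups have rational coefficients. Let $\mathfrak q_j$ be the Nakajima correspondences, normalized as in \cite{MN}, and put $\p_j=(-1)^{j-1}\mathfrak q_j$. For $\gamma\in A^*(S)$, we write $\p_{j_1}\cdots\p_{j_\ell}(\gamma)$ for the product evaluated on the pushforward of $\gamma$ to the small diagonal of $S^\ell$.

\begin{theorem}\label{t3}
In $\prod_nA^*(S^{[n]})$ we have
\begin{equation}\label{expo}
\sum_ns(\alpha^{[n]})=\exp\Big(\sum_{\mu\neq\emptyset}\p_{\mu_1}\cdots\p_{\mu_\ell}(\gamma_\mu)\Big)|0\rangle .
\end{equation}
Setting $\nu=rn+\ell-1$, the class $\gamma_\mu\in A^*(S)$ is the coefficient of $z_\mu$ in
\begin{multline*}
\frac{s\log\U}{\nu(\nu-1)}+\frac{c_1\log\U+sK_S\log A_3}{\nu}+c_2\log A_0+c_1^2\log A_1\\
+\mathrm{td}_2(S)\log A_2+c_1K_S\log A_3+K_S^2\log A_4 .
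\end{multline*}
\end{theorem}

By Lagrange inversion,
$$[z_\mu]\log\U=\frac{(-1)^{\ell-1}}{|\Aut\mu|}\,(rn+1)\cdots(rn+\ell-1)\prod_i\binom{r\mu_i}{\mu_i}.$$
The two terms involving $\log\U$ are polynomials in $r$ after cancellation, and are to be read as such when a denominator vanishes. We have $\nu=0$ only if $r=0$, and then the coefficient of $K_S$ is to be read as $0$.

\subsection{Strategy of proofs}
Theorem \ref{t1} follows by applying the vanishing method of \cite{MOP} to the strata. Theorem \ref{t3} then follows from a homogeneity property.

Theorem \ref{t2} needs a different argument. Lehn's formula gives a functional equation in which $-K_S$ appears as a small parameter $\ep$. We convert it into a linear differential equation whose classical limit is a rational curve. The nodes of this curve correspond to the roots $\xi_i$. The series $A_3$ and $A_4$ come from the first and second corrections in $\ep$. The main step is to integrate the second correction, which we do by applying the residue theorem to the form \eqref{Xi}.

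The series we use are generating functions of the $b$-deformed weighted Hurwitz numbers of Chapuy and Do\l\k{e}ga \cite{CD}; see \cite{Mo} for the relation to Hilbert schemes. In that language, Theorem \ref{t1} concerns orientable covers of genus at most one, for which the spectral curve is known \cite{ACEH}, and the first term of $\gamma_\mu$ is the count of Bousquet-M\'elou and Schaeffer \cite{BS}. Theorem \ref{t2} concerns the projective plane and the Klein bottle. Our functional equation is a form of the constraints of \cite{CDO1}, written with the Lax operator of Nazarov and Sklyanin \cite{NS}. For spectral curves of degree two, such constraints are solved by a recursion in \cite{CDO2}. We do not treat the problem for families of surfaces raised in \cite{MOP}.

\section{Nakajima operators}

\subsection{Universality}\label{univ}
In cohomology, the existence of \eqref{expo} is known \cite{BN}. We need a more precise version. Let $\varrho_i$ be the Chern roots of $\alpha$, and put
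\begin{equation}\label{G}
G(x)=\prod_i(1+x-\varrho_i)^{-1}=\sum_kg_kx^k.
\end{equation}
The $g_k$ are polynomials in $s,c_1,c_2$, so they make sense in every rank. We use three facts.
\begin{itemize}
\item[(i)] For $j>0$ we have $[\p_{-j},\p_j]=-j[\Delta]$, and $[\p_i,\p_j]=0$ if $i+j\neq0$. The adjoint of $\mathfrak q_j$ is $-\p_{-j}$.
\item[(ii)] By Lehn's formula \cite{L}, proved for Chow groups in \cite{MN}, multiplication by $-c_1(\mathcal O^{[n]})$ is the operator
$$\mathfrak D=-\frac12\sum_{i,j>0}(\p_i\p_j\p_{-i-j}+\p_{i+j}\p_{-i}\p_{-j})(1)+\sum_{j>0}\frac{j-1}2\,\p_j\p_{-j}(K_S).$$
\item[(iii)] On the incidence variety $S^{[n,n+1]}$, we have $\alpha^{[n+1]}=\alpha^{[n]}+\alpha\otimes\mathcal N$ for the line bundle $\mathcal N=\mathcal O^{[n+1]}-\mathcal O^{[n]}$. Hence conjugating $\p_1(1)$ by multiplication with the Segre class gives $\sum_k(\ad\mathfrak D)^k\p_1(g_k)$, as in \cite{L}.
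\end{itemize}

Now regard $\ep,\hbar$ and the $g_k$ as indeterminates, with $G$ a polynomial of large degree. Set $z_j^*=\hbar j\,\partial/\partial z_j$ and
\begin{gather*}
\mathsf D=\frac1{2\hbar}\sum_{i,j>0}(z_iz_jz_{i+j}^*+z_{i+j}z_i^*z_j^*)+\frac\ep\hbar\sum_{j>0}\frac{j-1}2z_jz_j^*,\\
X=G(\ad\mathsf D)(-z_1/\hbar).
\end{gather*}
Define $\mathbf F$ by $Z=e^X\cdot1=e^{-\mathbf F/\hbar}$.

\begin{proposition}\label{p1}
The coefficients of $\mathbf F$ are polynomials in $\ep,\hbar$ and the $g_k$. The coefficient of $z_\mu\ep^i\hbar^j$ is a linear combination of monomials $g_{k_1}\cdots g_{k_n}$ with
\begin{equation}\label{hom}
k_1+\dots+k_n=n+\ell+i+2j-2 .
\end{equation}
After substituting \eqref{G}, $\ep=-K_S$ and $\hbar=-c_2(S)$, equation \eqref{expo} holds with $\gamma_\mu=[z_\mu]\mathbf F$, and $\mathsf S_\alpha=\exp\int_S\mathbf F$.
\end{proposition}

\begin{proof}
Give $z_j$ weight $j$ and $z_j^*$ weight $-j$. Consider normally ordered expressions of positive weight, with polynomial coefficients and bounded length in each weight. After division by $\hbar$, they form a Lie algebra which is normalized by $\mathsf D$. Send
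$$\hbar^{-1}\gamma\,z_{i_1}\cdots z_{j_1}^*\cdots\ \longmapsto\ -\p_{i_1}\cdots\p_{-j_1}\cdots(\gamma).$$
This respects commutators. Indeed, by (i) and the self-intersection formula for $\Delta$, a term with $k\geq1$ contractions carries the factor $(-1)^kc_2(S)^{k-1}$ on both sides. The image of $\mathsf D$ is $\mathfrak D$. Since $\sum_n[S^{[n]}]=e^{\p_1(1)}|0\rangle$, fact (iii) shows that the image of $e^X$ takes $|0\rangle$ to $\sum_n s(\alpha^{[n]})$.

By the Campbell--Hausdorff formula and induction on the weight, we can write $e^X=e^{X'}e^{X''}$ with $X',X''$ in the Lie algebra, where $X'$ involves no $z_j^*$ and every monomial of $X''$ involves some $z_j^*$. In both representations $X''$ kills the vacuum. Thus $X'=-\mathbf F/\hbar$, which proves polynomiality and \eqref{expo}.

To obtain \eqref{hom}, give $z_j,z_j^*,\ep$ degree $1$ and $\hbar$ degree $2$, so that $\mathsf D$ has degree $1$. In particular, each coefficient involves finitely many $g_k$, and $G$ may be taken to be a power series.

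Finally, $\mathfrak q_{\mu_1}(1)\cdots\mathfrak q_{\mu_\ell}(1)|0\rangle=|\Aut\mu|\,[S^{[\mu]}]$. So $\mathsf S_\alpha$ is the pairing of \eqref{expo} with $\exp(\sum_j z_j\mathfrak q_j(1)/j)|0\rangle$. By (i), this pairing replaces each $\p_j$ by $z_j$ and integrates over the corresponding factor $S$.
\end{proof}

Thus $\gamma_\mu$ is a universal combination of $1,c_1,K_S$ and the five classes $c_2$, $c_1^2$, $\mathrm{td}_2(S)$, $c_1K_S$, $K_S^2$. The coefficients of these five classes in $\mathbf F$ are the series $\log A_i$, which proves \eqref{fact}. For fixed $\mu$, all eight coefficients are polynomials in $s$.

\subsection{A functional equation}
We write $[\ ]_{\ge0}$ for the part of a Laurent series with nonnegative exponents.

\begin{proposition}\label{p2}
Set $\hbar=0$. For a new variable $Y$, put
$$v=\sum_{j\geq1} j\frac{\partial\mathbf F}{\partial z_j}Y^j,\qquad
\Lambda\phi=\Big[\ep Y\frac{d\phi}{dY}+\Big(\sum_jz_jY^{-j}-v\Big)\phi\Big]_{\ge0}.$$
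Then $v=Y\,G(\Lambda)1$.
\end{proposition}

\begin{proof}
Let $\hat\Lambda$ be defined like $\Lambda$, with $\sum_j z_j^*Y^j$ in place of $-v$. We prove
\begin{equation}\label{master}
\sum_jY^{j-1}z_j^*Z=-G(\hat\Lambda)Z .
\end{equation}
Dividing by $Z$ and setting $\hbar=0$ then gives the result. By homogeneity, we may take $\hbar=\vartheta$ and $\ep=1-\vartheta$, with $\vartheta$ an indeterminate.

Put $z_j=\vartheta(y_1^j+\dots+y_M^j)$ with $M$ large. Then $\mathsf D$ is the Laplace--Beltrami operator. Its eigenvalue on the Jack polynomial $J_\lambda$ of parameter $1/\vartheta$ is the sum of the contents $(j-1)-\vartheta(i-1)$ of the boxes $(i,j)\in\lambda$. Moreover, $z_1J_\lambda$ involves only partitions obtained by adding one box to $\lambda$; see \cite{St} for both facts. Hence
$$Z=\hat G\,e^{-y_1-\dots-y_M},$$
where $\hat G$ multiplies $J_\lambda$ by the product of the values of $G$ at the contents.

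Following the idea of \cite{SV}, we realize $\hat\Lambda$ through Dunkl operators. With $\tau_{ij}$ the transpositions, let
$$T_i=\frac{\partial}{\partial y_i}+\vartheta\sum_{j\ne i}\frac{1-\tau_{ij}}{y_i-y_j},\qquad
X_i=T_iy_i-\vartheta\sum_{j<i}\tau_{ij}-1-\vartheta(M-1).$$
The $X_i$ commute and are diagonalizable with eigenvalues in $\mathbb Z_{\ge0}-\vartheta\mathbb Z_{\ge0}$. The polynomial $J_\lambda$ is a sum of joint eigenvectors whose eigenvalues are permutations of the numbers $\lambda_i-\vartheta(i-1)$; see \cite{KS,DO}. Therefore
$$\hat G=\prod_i\Gamma(X_i),\qquad\text{where}\quad \Gamma(j-\vartheta i)=\prod_{0\le l<j}G(l-\vartheta i).$$
Let $\Psi=T_1\tau_{12}\tau_{23}\cdots\tau_{M-1,M}$. The relations $[T_i,T_j]=0$, $[T_i,y_j]=-\vartheta\tau_{ij}$ for $i\ne j$, and $[T_i,y_i]=1+\vartheta\sum_{j\ne i}\tau_{ij}$ give
$$\Psi X_i=X_{i+1}\Psi\quad(i<M),\qquad \Psi X_M=(X_1+1)\Psi .$$
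Thus $\Psi\hat G=G(X_1)\hat G\Psi$. On symmetric functions $\Psi=\partial/\partial y_1$, so
$$\partial Z/\partial y_1=-G(X_1)Z.$$
Set $Y=y_1$. For symmetric $f$, we have $\partial f/\partial y_1=\sum_j Y^{j-1}z_j^*f$ and
$$X_1(Y^if)=\Big((1-\vartheta)i+\sum_{j=1}^iz_jY^{-j}+\sum_{j\ge1}Y^jz_j^*\Big)Y^if=\hat\Lambda(Y^if).$$
This proves \eqref{master}.
\end{proof}

\section{$K3$ surfaces}

\subsection{Residue calculations}
On a $K3$ surface, the quantities
$$d=sc_2+\tfrac{1-s}2c_1^2+1-s^2,\qquad \chi=\tfrac12c_1^2-c_2+2s$$
are affine coordinates on the $(c_1^2,c_2)$-plane. Theorem \ref{t1} asserts that $\mathsf S_\alpha$ equals
$$\mathsf S'=\V^d\,\U^{\chi-d+1}\,\W^{-1}.$$
For the change of variables \eqref{change}, we have $\det(\partial\log z_i/\partial\log t_j)=\W/\U$. Lagrange--Good inversion gives
\begin{equation}\label{good}
[z_\mu]\,\mathsf S'=[t_\mu]\ \V^d\,\U^{\chi-d-rn}.
\end{equation}
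In particular, Corollary \ref{k3} follows from Theorem \ref{t1}.

\subsection{Vanishing results}
\begin{lemma}\label{van}
Let $s\ge2$, $d\in\{0,1\}$, and let $\chi$ be an integer with $rn+d\le\chi<rn+\ell$. Then $[z_\mu]\,\mathsf S_\alpha=[z_\mu]\,\mathsf S'=0$.
\end{lemma}

\begin{proof}
The function on the right of \eqref{good} is a polynomial of degree less than $\ell$, which gives the second vanishing. By \cite[Section 2.2]{MOP}, for $s\geq 2$, $d\in\{0,1\}$ and $\chi\ge rn+d$, there is a bundle $E$ with these invariants on a $K3$ surface such that $h^0(E)=\chi$ and $H^0(E)\otimes\mathcal O\to E^{[n]}$ is surjective. The Segre classes of $E^{[n]}$ then vanish in degrees above $\chi-sn$. Since $n+\ell>\chi-sn$, the integral over $S^{[\mu]}$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
By polynomiality in $s$, we may assume $s\ge2$. We compare the coefficients of $z_\mu$ in $\log\mathsf S_\alpha$ and $\log\mathsf S'$ by induction on $\ell$. Their difference is an affine function of $(d,\chi)$. By induction it equals $[z_\mu](\mathsf S_\alpha-\mathsf S')$. If $\ell\ge2$, Lemma \ref{van} shows that it vanishes at $(0,rn)$, $(0,rn+1)$ and $(1,rn+1)$, hence identically.

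Let $\mu=(j)$. At $z=\ep=0$, Proposition \ref{p2} reads $v=YG(-v)$. So the coefficient of $z_j$ in $\mathbf F|_{\ep=\hbar=0}$ is $j^{-2}[w^{j-1}]G(-w)^j$. Its part of codimension two is
$$\frac1j\binom{rj}{j-1}\Big(\frac{j+1}2c_1^2-c_2\Big).$$
This agrees with the stated $A_0$ and $A_1$, because $j\binom{rj}j=(sj+1)\binom{rj}{j-1}$. The affine function is therefore constant, and it vanishes at $(0,rj)$. \qed

\subsection{Proof of Theorem \ref{t3}}
Write $\gamma_\mu=f+f'c_1+f''K_S+\dots$. Take all Chern roots equal to $\varrho$, so that $c_1=s\varrho$, $c_2=\binom s2\varrho^2$, and $g_k$ is proportional to $(1-\varrho)^{-s-k}$. By \eqref{hom}, the coefficient of $z_\mu\ep^i$ in $\mathbf F|_{\hbar=0}$ is proportional to $(1-\varrho)^{1-\nu-i}$. Expanding in $\varrho$ and using Theorem \ref{t1}, we find
$$sf'=(\nu-1)f,\qquad \binom\nu2f=[z_\mu]\Big(\binom s2\log A_0+s^2\log A_1\Big)=\frac s2\,[z_\mu]\log\U,$$
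as well as
\begin{equation}\label{twist}
\nu f''=s\,[z_\mu]\log A_3 .
\end{equation}
These are identities of polynomials in $s$. For $r=0$ and $\varrho=0$, Proposition \ref{p2} gives $v=Y(1-v)$. This does not involve $\ep$, so $f''=0$. \qed

\section{The spectral curve}

Until Section \ref{last}, we assume $s\ne0,-1$ and $N\ge3$. We take $G=(1+x)^{-s}$ and write
$$\mathbf F|_{\hbar=0}=F_0+\ep F_1+\ep^2F_2+\dots.$$
By \eqref{twist} and Noether's formula,
\begin{equation}\label{F12}
s\log A_3=F_1-\sum_j(rj+1)z_j\frac{\partial F_1}{\partial z_j},\qquad \log A_4=F_2-\frac1{12}\log A_2 .
\end{equation}
Let $\mathcal O=\Q[[t_1,\dots,t_N]]$. Let $\mathbb K$ be an algebraic closure of its fraction field, with a valuation extending the order in $t$. A \emph{constant} means an element of $\overline\Q\subset\mathbb K$.

\subsection{The curve and its nodes}
Consider the functions
$$y=w(1-w)^s,\qquad x=(1-w)B(w)=1-w+\sum_jt_jx^{(j)},$$
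and set
$$Y=\U^ry,\qquad \partial=y\frac d{dy},\qquad \omega=\frac{dy}y=\frac{(1-rw)\,dw}{w(1-w)},\qquad c=\frac1r .$$
Away from $w=0,1,\infty$, the only ramification point of $y$ is $c$, and it is simple. The following table lists the degree $k$ of $y$, its zeros and poles, the number $m$ in \eqref{WH}, and two numbers $e,e'$ used below.
$$\begin{array}{c|cccccc}
&k&y=0&y=\infty&m&e&e'\\\hline
s>0&r&w=0,1&w=\infty&sN&m+r/2&s-1-m\\
s<-1&-s&w=0,\infty&w=1&-rN-1&r/2&-r
\end{array}$$

The polynomial $B_j$ is the part with nonpositive exponents in the expansion of $y^{-j}/(1-w)$ at $w=0$. Thus $x^{(j)}=y^{-j}+O(w)$. Consequently the form $dx^{(j)}+jx^{(j)}\omega$ is regular at $0$, and it is regular at $1$ since $x^{(j)}(1)=0$. Its leading term at $\infty$ gives
\begin{equation}\label{ode}
dx^{(j)}+jx^{(j)}\omega=-(rj+1)\binom{rj}j\,dw .
\end{equation}
In particular, $x'(c)=-\W$. Since $B(1)=\V$ and $B(\infty)=\U$, we also have
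\begin{equation}\label{lead}
x\sim t_Nw^{-N}\ \text{ at }0,\qquad x\sim\V(1-w)\ \text{ at }1,\qquad x\sim-\U w\ \text{ at }\infty .
\end{equation}
The last relation gives $x^r\sim-Y$ at $\infty$.

The ordered pairs of distinct points of $\mathbb P^1\setminus\{0,1,\infty\}$ with the same value of $y$ are the pairs $(p(\xi),q(\xi))$ with $\xi\ne0,\infty$ and $\xi^r,\xi^s\ne1$. The parameter is recovered as $\xi=(1-q)/(1-p)$, and
\begin{equation}\label{diff}
x(p)-x(q)=(q-p)D .
\end{equation}
At the excluded roots of unity, $D$ takes one of the values $\U,\V,\W$. So the $(p_i,q_i)$ are exactly the pairs identified by the map $(x,y)$. The $p_i$ have positive valuation, and the top coefficient of $D$ is $\pm t_N$.

Up to scale, $B$ is the generic polynomial of degree $N\ge3$ in $1/w$. Such polynomials separate subschemes of length $4$. Hence, in a given unramified fiber of $y$, two coincidences among the values of $x$ impose two conditions on $B$, and so does one coincidence of second order. A coincidence between distinct points of the fiber through $c$ imposes one condition. It follows that the $\xi_i$ are simple roots of $D$, and that the values $y(q_i)$ and $y(c)$ are all distinct.

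Let $\Pi(w)=\prod(x(w)-x(w'))$, where $w'$ runs over the other $k-1$ points of the fiber of $y$ through $w$. By the above and \eqref{lead},
\begin{equation}\label{Pi}
\Pi=\Pi_*\,w^{-N(k-1)}(w-1)^{e'}(w-c)\prod_i(w-p_i)(w-q_i),
\end{equation}
where $\Pi_*$ is a constant times a monomial in $\U$ and $t_N$. The leading coefficient of $\Pi$ at $w=0$ is $t_N^{k-1}$.

\subsection{A differential operator}
In Proposition \ref{p2}, set $z_j=0$ for $j>N$, and put
$$u_-=1+\sum_jt_jy^{-j},\qquad u^\circ=u_--v,\qquad \mathcal L\phi=[\ep\partial\phi+u^\circ\phi]_{\ge0}.$$
The functional equation becomes
\begin{equation}\label{fe}
v=Y\mathcal L^{-s}1 .
\end{equation}
It has a unique solution in $y\mathcal O[[y,\ep]]$, and the same holds at $\ep=0$. Indeed, if $y$ and $\ep$ have degree $1$ and $t_j$ has degree $j+1$, then $\mathcal L-1$ raises the order, so the right side is a contraction in $v$.

Let $\hx=\ep\partial$. Operators which are polynomials in $\hx$ commute modulo $\ep$. For $\phi\in\mathcal O[[y,\ep]]$, define the operator
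$$Q_n(\phi)=\sum_{j=0}^{n-1}\hx^{\,n-1-j}\circ(\mathcal L^j\phi).$$
Since $\phi\circ(\hx-u^\circ)=\hx\circ\phi-(\ep\partial\phi+u^\circ\phi)$, the product with $\hx-u^\circ$ telescopes:
$$Q_n(\phi)(\hx-u^\circ)=\hx^n\circ\phi-\mathcal L^n\phi+\dots.$$
The omitted terms have order less than $n$ and involve only negative powers of $y$. Define $P=P'(\hx-u^\circ)$, where
$$P'=\begin{cases}(\hx-\ep)^s-YQ_s(v/Y)&\text{if }s>0,\\ Q_{k}(1)+Y^{-1}&\text{if }s<-1.\end{cases}$$
Equation \eqref{fe} and the identity $Y\hx Y^{-1}=\hx-\ep$ give
\begin{equation}\label{P}
P=\begin{cases}(\hx-\ep)^s(\hx-u_-)+Y+P''&\text{if }s>0,\\ \hx^{k}+y^{-1}P''&\text{if }s<-1,\end{cases}
\end{equation}
where $P''$ has order less than $|s|$ and coefficients in $\mathcal O[1/y][[\ep]]$. Thus $P$ is monic of order $k$, and its coefficients are Laurent polynomials in $y$.

\begin{lemma}\label{classical}
Modulo $\ep$, we have $P=\prod_{y(w)=y}(\hx-x(w))$.
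\end{lemma}

\begin{proof}
Call the product $\tilde P$. Let $\tilde u=u_--\tilde v$ be the expansion of $x$ at $w=0$ in the coordinate $y$, and write $\tilde P=\tilde P'(\hx-\tilde u)$.

Suppose $s>0$. By \eqref{lead}, we have $\tilde P'=\hx^s-Y\sum_{j<s}\hx^{s-1-j}\phi_j$ with $\phi_j\in\mathcal O[[y]]$, and $[\tilde P/Y]_{\ge0}=1$. Comparing powers of $\hx$ gives
$$\phi_0=\tilde v/Y,\qquad \phi_{j+1}=[\tilde u\phi_j]_{\ge0},\qquad [\tilde u\phi_{s-1}]_{\ge0}=1.$$
Suppose $s<-1$. Then $\tilde P'=Y^{-1}+\sum_{j<k}\hx^{k-1-j}\phi_j$ with $\phi_j\in\mathcal O[[y]]$, and $[\tilde P]_{\ge0}=\hx^k$. Hence
$$\phi_0=1,\qquad \phi_{j+1}=[\tilde u\phi_j]_{\ge0},\qquad [\tilde u\phi_{k-1}]_{\ge0}=\tilde v/Y.$$
In both cases $\tilde v$ solves \eqref{fe} at $\ep=0$. By uniqueness, $\tilde v=v$ and $\tilde P'=P'$ modulo $\ep$.
\end{proof}

The operator $\hx-u$ is a right factor of $\sum_j C_j\hx^j$ if and only if
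\begin{equation}\label{ric}
\sum_jC_j(\hx+u)^j1=0 .
\end{equation}
By Lemma \ref{classical}, equation \eqref{ric} for $P$ has a unique solution
$$u=x+\ep a+\ep^2b+\dots\in\mathbb K(w)[[\ep]].$$
Each step of the recursion divides by $\Pi$, so $a$ and $b$ have poles only at $0,1,\infty,c,p_i,q_i$. By uniqueness, the expansion of $u$ at $w=0$ is $u^\circ$. Thus
\begin{equation}\label{ab}
a=-\sum_jj\frac{\partial F_1}{\partial z_j}Y^j,\qquad b=-\sum_jj\frac{\partial F_2}{\partial z_j}Y^j\qquad\text{at }w=0 .
\end{equation}
These series lie in $w\mathcal O[[w]]$, so they converge at every point of positive valuation. Therefore \emph{$a$ and $b$ are regular at the $p_i$}.

From now on, subscripts on $x,u,a,b,\Pi$ denote their values on the sheets of $y$. If $\hx-u_j$ is a right factor of an operator $Q\cdot(\hx-u_l)$ with $l\ne j$, then $\hx-\hat u_j$ is a right factor of $Q$, where
\begin{equation}\label{miura}
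\hat u_j=u_j+\ep\,\partial\log(u_j-u_l).
\end{equation}
This follows by applying $\hx-u_l$ to a formal solution of $(\hx-u_j)\psi=0$.

\subsection{Local analysis}
Over $y(q_i)$, let sheet $1$ pass through $q_i$ and sheet $2$ through $p_i$. Over $y(c)$, let sheets $1$ and $2$ be the ones through $c$. In both cases, put $f=x_1-x_2$. At $c$ we use the coordinate $\zeta$ with $\zeta^2=\log(y/y(c))$. Then $f=2\gamma\zeta+O(\zeta^3)$, where $\gamma$ is a nonzero constant times $\W$.

\begin{lemma}\label{coll}
The functions
$$a_1+a_2+\partial\log f,\qquad b_1+b_2+\partial\Big(\frac{a_1-a_2}f\Big)$$
are regular at $y(q_i)$ and at $y(c)$. At $y(c)$, moreover,
$$a_1-a_2=O(\zeta^{-1}),\qquad b_1-b_2=-\frac5{16\gamma\zeta^5}+O(\zeta^{-3}).$$
\end{lemma}

\begin{proof}
Modulo $\ep$, the factor $(\hx-x_1)(\hx-x_2)$ of $P$ is coprime to the complementary factor at the given value of $y$. By Hensel's lemma, it lifts to a right factor $\hx^2-E_1\hx+E_2$ of $P$ with regular coefficients. By uniqueness, $u_1$ and $u_2$ solve \eqref{ric} for this factor. With $\rho=(u_1-u_2)/2$, these two equations give
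\begin{align*}
E_1&=u_1+u_2+\ep\,\partial\log\rho,\\
\frac{E_1^2}4-\frac\ep2\,\partial E_1-E_2&=\rho^2+\ep^2\Big(\frac34\Big(\frac{\partial\rho}\rho\Big)^2-\frac{\partial^2\rho}{2\rho}\Big).
\end{align*}
Now take the coefficients of $\ep$ and $\ep^2$. At $c$ and for $\ep=0$, the last bracket is $\frac5{16}\zeta^{-4}+O(\zeta^{-2})$.
\end{proof}

\begin{lemma}\label{punct}
At $w=1$, the functions $a$ and $xb$ are regular with constant values, and $\Res_1a\omega=e$. At $w=\infty$, the function $a$ is regular with constant value, and $b$ vanishes.
\end{lemma}

\begin{proof}
We use $P$ at the pole of $y$, and $P'$ at the zero of $y$ other than $w=0$. In the second case, the solution of \eqref{ric} is $\hat u=u+\ep\,\partial\log(u-u^\circ)$.

At $w=1$, put $n=|s|$, $\tau=1-w$ and $\mathcal R=\mathbb K[[\tau,\ep/\tau]]$. The operator is $\hx^n$ if $s<-1$ and $(\hx-\ep)^n$ if $s>0$, plus terms of lower order with coefficients $O(\tau^n)$. Write $\tau\phi$ for $u$ in the first case and for $\hat u-\ep$ in the second, and divide \eqref{ric} by $\tau^n$. Hensel's lemma gives $\phi\in\mathcal R$ with constant term $\V$. Modulo $\tau\mathcal R$, the equation is that of the model
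$$(\hx+\tau\phi)^n1=(\V\tau)^n,\qquad \partial=\frac\tau s\frac d{d\tau}.$$
Hence, for some rational number $\kappa$,
$$\tau\phi\equiv\V\tau-\frac{n-1}{2s}\,\ep+\kappa\,\frac{\ep^2}{\V\tau}+\dots\pmod{\tau^2\mathcal R}.$$
For $s>0$, we recover $u$ from $\hat u$ by iteration. Since $u^\circ=t_Ny^{-N}(1+O(y))$, we get $u\equiv\hat u+N\ep$ modulo $\tau^2\mathcal R$. The claims at $w=1$ follow, because $\Res_1\omega=s$.

At $w=\infty$, put $n=|r|$. The operator is $\hx^n+\sum_{j<n}C_j\hx^j+Y^\sigma$ with regular $C_j$. The value of $C_{n-1}$ is $-1-s\ep$ if $s>0$, and $1$ if $s<-1$. Write the solution as $x+\phi$, subtract from \eqref{ric} its value at $\ep=0$, and divide by $x^{n-1}$. We find that
$$n\phi+\frac\ep r\binom n2+C_{n-1}-C_{n-1}|_{\ep=0}$$
is $1/w$ times a differential polynomial in $\phi$ with regular coefficients. So $\phi$ is regular, and its value at $\infty$ is a rational multiple of $\ep$. For $s<-1$, passing from $\hat u$ to $u$ adds $N\ep+O(1/w)$.
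\end{proof}

By Lemma \ref{coll}, the form $a\omega$ has simple poles at $q_i$ and $c$, with residues $-1$ and $-\frac12$. Together with Lemma \ref{punct}, this determines it:
\begin{equation}\label{a}
a\,\omega=d\log\frac{(1-w)^e}{(1-rw)^{1/2}\prod_i(1-w/q_i)} .
\end{equation}

Call a Puiseux series at $y=0$ or $y=\infty$ \emph{tame} if it has no pole and its value is a constant. By \eqref{lead} and Lemma \ref{punct}, the following are tame for all sheets $j\ne l$:
\begin{equation}\label{tame}
a_j,\qquad \partial\log x_j,\qquad \partial\log(x_j-x_l),\qquad \frac{x_j}{x_j-x_l}.
\end{equation}

\begin{lemma}\label{xb}
The sum of the residues of $xb\,\omega$ at $c,q_1,\dots,q_m$ is a constant.
\end{lemma}

\begin{proof}
Let $\CT$ denote the coefficient of $y^0$. To a monic operator $\hx^n-E_1\hx^{n-1}+E_2\hx^{n-2}-\cdots$ attach $I=\CT(E_1^2-2E_2)$. This is additive under products, since $\CT\circ\,\partial=0$. The coefficients of $P$ are Laurent polynomials, so $I(P)$ can be computed at $y=0$ or at $y=\infty$.

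At either point, repeated use of \eqref{miura} splits $P$ into factors $\hx-\tilde u_j$. The coefficient of $\ep^2$ in $I(P)$ is then $\sum_j\CT(2x_j\tilde b_j+\tilde a_j^2)$. One application of \eqref{miura} adds $\partial\log(x_j-x_l)$ to $a_j$, which stays tame. It changes $\CT(x_jb_j)$ by
$$-\CT\Big((a_j-a_l)\frac{\partial x_j}{x_j-x_l}\Big),$$
which is a constant by \eqref{tame}. Therefore the values of $\sum_j\CT(x_jb_j)$ at $y=0$ and at $y=\infty$ differ by a constant. This difference is the sum of the residues of $xb\,\omega$ at $w=0,1,\infty$, and we conclude by the residue theorem.
\end{proof}

\section{The canonical class}

Let $\delta$ be the exterior derivative in the variables $t_j$, taken at fixed $w$ or $\xi$. Put
$$\eta=\delta x,\qquad \lambda=\delta\log\U,\qquad h^{(j)}=-\frac1j\Big(x^{(j)}+(rj+1)\binom{rj}j(w-1)\Big),$$
and $h=\sum_jh^{(j)}\delta t_j$. By \eqref{ode}, we have $dh=\eta\,\omega$. The function $h-r\lambda x$ is a polynomial in $1/w$ and vanishes at $w=1$. Since $\delta z_j=\U^{rj}(\delta t_j+rjt_j\lambda)$, equation \eqref{ab} gives
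\begin{equation}\label{var}
\delta F_1=\Res_0\,(h-r\lambda x)\,a\,\omega,\qquad \delta F_2=\Res_0\,(h-r\lambda x)\,b\,\omega .
\end{equation}

\subsection{The series $A_3$}\label{sA3}
Let $\mathcal B(\phi)=\Res_0\phi\,a\,\omega$. Let $\mathcal B_0$ be defined in the same way using
$$a\,\omega|_{t=0}=\frac{rs\,w\,dw}{2(1-w)(1-rw)}.$$
We write $\oint$ for the residue at $\xi^\sigma=0$, taken after expanding in powers of $t$. By \eqref{WH}, we have $\oint\log D\,d\xi/\xi=\sigma\log D_0$.

\begin{lemma}\label{Bl}
If $\phi$ is a polynomial in $1/w$, then
$$\mathcal B(\phi)=\mathcal B_0(\phi)+\frac12\oint\log D\ d\big(\phi(p)-\phi(q)\big).$$
\end{lemma}

\begin{proof}
By \eqref{diff}, the ratio of $\Pi$ to its value at $t=0$ is $\prod_{p(\xi)=w}D(\xi)$. By \eqref{Pi}, up to a factor independent of $w$, this ratio is also
\begin{equation}\label{ratio}
\prod_i(1-p_i/w)\cdot\Big((1-w)^{r/2-e}\prod_i(1-w/q_i)\Big).
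\end{equation}
Multiply its logarithm by $d\phi$ and take the residue at $0$. The first product contributes nothing. By \eqref{a}, the bracket contributes $\mathcal B(\phi)-\mathcal B_0(\phi)$. Since $p$ vanishes only at $\xi^\sigma=0$, the residue also equals $\oint\log D\,d\phi(p)$. The coefficients of this integrand are Laurent polynomials in $\xi$, so the substitution $\xi\mapsto1/\xi$ turns it into $-\oint\log D\,d\phi(q)$.
\end{proof}

Set $H=\sum_jt_jh^{(j)}-rw-rx$. This is a polynomial in $1/w$, with
$$dH=x\,\omega-\frac{dw}w-r\,dx,\qquad \delta H=h-r\eta .$$
By \eqref{F12} and \eqref{ab}, we have $s\log A_3=F_1-\mathcal B(H)$. Hence \eqref{var} and Lemma \ref{Bl} give
$$s\,\delta\log A_3=r\,\mathcal B(\eta-\lambda x)-\frac12\oint\frac{\delta D}D\,d\big(H(p)-H(q)\big).$$
Put $g=q-p$. By \eqref{diff},
$$d\big(H(p)-H(q)\big)=gD\,\omega-s\,\frac{d\xi}\xi-r\,d(gD).$$
Lemma \ref{Bl} and an integration by parts give
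$$\mathcal B(\eta-\lambda x)=\mathcal B_0(\eta-\lambda x)-\frac12\oint g\,(\delta D-\lambda D)\frac{dD}D .$$
The terms $g\,\delta D\,dD/D$ cancel, and we are left with
$$s\,\delta\log A_3=\frac{\sigma s}2\,\delta\log D_0+\Big(r\mathcal B_0(\eta)-\frac12\oint\delta D\,(g\omega-r\,dg)\Big)+L\lambda,$$
where $L=\frac r2\oint g\,dD-r\mathcal B_0(x)$.

The middle term has constant coefficients, and $L$ is a linear form in $t$. So $L\lambda$ is closed, which forces $L=\kappa(\U-1)$ for a constant $\kappa$. The coefficient of $t_1$ in $D$ is $r+1/(pq)$, and $\mathcal B_0(x^{(1)})=0$. Therefore
$$\kappa=\frac12\oint(q-p)\,d\Big(\frac1{pq}\Big)=\oint\xi^{-s}\,d\Big(\frac1q\Big)=\begin{cases}s&\text{if }s>0,\\0&\text{if }s<-1.\end{cases}$$
It follows that $2\log A_3-\log(\R/\U)$ is a linear form in $t$.

We compare linear terms. The first two coefficients of $B_j$ are $\binom{rj}j$ and $\frac1r\binom{rj}j$, so
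$$[t_j]\,s\log A_3=-rj\,\mathcal B_0(h^{(j)})=r\,\mathcal B_0(x^{(j)})=\frac s2\Big(B_j(c)-2\binom{rj}j\Big).$$
On the other hand, a monomial $\xi^i$ in $B_j(q)$ contributes $(\xi^{-i}-\xi^{i+1})/(1-\xi)$ to $D$. This has constant term $1$ if $i\ge0$, and $-1$ if $i<0$. The function $1/q$ is a polynomial in $\xi$ if $s>0$, and involves only negative powers if $s<-1$. Since $q(1)=c$, in both cases
\begin{equation}\label{linR}
[t_j]\log\R=B_j(c)-\binom{rj}j .
\end{equation}
The linear form is zero, so $A_3^2=\R/\U$.

\subsection{Residues at the nodes}
We write $\equiv$ for equality modulo constant linear combinations of $\delta\log\U$, $\delta\log\V$ and $\delta\log t_N$.

By Lemma \ref{punct}, the form $(h-r\lambda x)b\,\omega$ is regular at $\infty$. Its residue at $1$ is $\equiv0$, since $h/x$ has the value $s\,\delta\log\V$ there. From \eqref{var} and Lemma \ref{xb} we obtain
\begin{equation}\label{dF2}
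-\delta F_2\equiv\Res_c\,hb\,\omega+\sum_i\Res_{q_i}hb\,\omega .
\end{equation}
To evaluate the sum, we introduce a rational form on the $y$-line:
\begin{equation}\label{Xi}
\Xi=\frac12\sum_{j<l}\frac{\eta_j+\eta_l}{x_j-x_l}\,(\psi_j-\psi_l),\qquad \psi=a\,\omega+\frac13\,d\log\Pi .
\end{equation}
Here $j,l$ run over the sheets. The poles of $\Xi$ lie at $0,\infty,y(c)$ and the $y(q_i)$. Over $y=0$ and $y=\infty$, each $\eta_j/x_j$ tends to $\delta\log t_N$, $\delta\log\V$ or $\delta\log\U$. By \eqref{tame}, the residues of $\Xi$ at these two points are $\equiv0$. Hence so is the sum of its other residues.

\begin{lemma}\label{node}
Use $\xi$ as a coordinate near $y(q_i)$. Then
\begin{align*}
\Res_{q_i}hb\,\omega-\Res_{y(q_i)}\Xi&=\frac12\Res_{\xi_i}\frac{\delta f}f(a_1-a_2)\,\omega+\frac16\Big(\delta\log\frac{\Pi_1f}{\Pi_2^2}\Big)(\xi_i),\\
\Res_{c}hb\,\omega-\Res_{y(c)}\Xi&=-\frac18\,\delta\log\W-\frac1{12}\,\delta\log\Pi'(c).
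\end{align*}
\end{lemma}

\begin{proof}
The form $\psi$ has simple poles at $q_i,p_i,c$, with residues $-\frac23,\frac13,-\frac16$. In both cases, let $x_*$ be the common value of $x_1$ and $x_2$, and let
$$J=\frac12\Res\frac{\eta_1+\eta_2}f\,(a_1-a_2)\,\omega,$$
the residue being taken on the $y$-line. To leading order,
$$d\log(\Pi_1/\Pi_2)=\sum_{l\ge3}\frac{df}{x_*-x_l}.$$

At $y(q_i)$, we therefore have
$$\Res\Xi=J+\sum_{l\ge3}\frac{\frac16(\eta_1+\eta_2)-\frac13(\eta_1+\eta_l)+\frac16(\eta_2+\eta_l)}{x_*-x_l}.$$
The sum equals
$$-\frac16\sum_{l\ge3}\Big(\frac{\eta_1-\eta_l}{x_1-x_l}-2\,\frac{\eta_2-\eta_l}{x_2-x_l}\Big)=-\frac16\,\delta\log\frac{\Pi_1f}{\Pi_2^2}.$$
Since $b_2$ is regular, Lemma \ref{coll} and an integration by parts give
$$\Res_{q_i}hb\,\omega=\Res\frac{\eta_1}f(a_1-a_2)\,\omega .$$
As $\eta_1-\eta_2=\delta f$, the first formula follows.

At $y(c)$, the residue of $df/f$ on the $y$-line is $\frac12$. Thus
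$$\Res\Xi=J+\sum_{l\ge3}\frac{\frac16\eta(c)-\frac1{12}(\eta(c)+\eta_l)}{x_*-x_l}=J+\frac1{12}\,\delta\log\frac{\Pi'(c)}{\W}.$$
Split $h$ and $b$ into even and odd parts in $\zeta$. By Lemma \ref{coll}, the even parts contribute $J$ to $\Res_chb\,\omega$. The odd part of $h$ is $\frac23\,\delta\gamma\,\zeta^3+O(\zeta^5)$, and $\omega=2\zeta\,d\zeta$. So the odd parts contribute
$$\frac23\,\delta\gamma\cdot\frac{-5}{32\gamma}\cdot2=-\frac5{24}\,\delta\log\W .$$
This gives the second formula.
\end{proof}

\subsection{Summing over the nodes}
Consider the five functions
\begin{gather*}
\K_q=\frac{q(\xi)-q(\xi')}{\xi-\xi'},\qquad \K_p=\frac{p(\xi)-p(\xi')}{\xi-\xi'},\qquad \K_0=1-\xi\xi',\\
\K_+=q(\xi)-p(\xi'),\qquad \K_-=p(\xi)-q(\xi').
\end{gather*}
For each of them, put
$$\langle\K\rangle=\sum_{i,j}\frac{\partial\log\K}{\partial\xi}(\xi_i,\xi_j)\,\delta\xi_i .$$
Then $\delta\log\prod_{i,j}\K(\xi_i,\xi_j)$ equals $2\langle\K\rangle$ for the first three, and $\langle\K_+\rangle+\langle\K_-\rangle$ for the last two. Also put
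$$\theta=\delta\log\prod_i\xi_i,\qquad \pi_p=\delta\log\prod_i(p_i-c),\qquad \pi_q=\delta\log\prod_i(q_i-c).$$
By \eqref{a} and \eqref{diff}, as functions of $\xi$,
\begin{align*}
(a_1-a_2)\,\omega&=-d\log\Big(\xi^{-e}\Big(\frac{q-c}{p-c}\Big)^{1/2}\prod_j(\xi-\xi_j)\frac{\K_q(\xi,\xi_j)}{\K_-(\xi,\xi_j)}\Big),\\
f&=\pm\,t_N\,(p-q)\,\xi^{-m}\prod_j\xi_j^{-1}(\xi-\xi_j)\,\K_0(\xi,\xi_j).
\end{align*}
The product of the polar parts $\sum_j d\xi/(\xi-\xi_j)$ and $\sum_j\delta\xi_j/(\xi-\xi_j)$ has total residue zero. The other terms give
$$\sum_i\Res_{\xi_i}\frac{\delta f}f(a_1-a_2)\,\omega\equiv\langle\K_q\rangle-\langle\K_-\rangle-\langle\K_0\rangle+\frac{\pi_q-\pi_p}2+(m-e)\theta .$$
In $\Pi_1f/\Pi_2^2$ the factors $\xi-\xi_j$ cancel, so \eqref{Pi} gives
$$\sum_i\Big(\delta\log\frac{\Pi_1f}{\Pi_2^2}\Big)(\xi_i)\equiv\langle\K_q\rangle+\langle\K_-\rangle+\langle\K_0\rangle-2\langle\K_p\rangle-2\langle\K_+\rangle-m\theta .$$
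Also $\delta\log\Pi'(c)\equiv\pi_p+\pi_q$. Combining these with \eqref{dF2} and Lemma \ref{node}, we find
\begin{multline}\label{six}
6\,\delta F_2\equiv2\langle\K_0\rangle+2\langle\K_+\rangle+2\langle\K_-\rangle+2\langle\K_p\rangle-4\langle\K_q\rangle\\
+2\pi_p-\pi_q+(3e-2m)\theta+\tfrac34\,\delta\log\W .
\end{multline}

We simplify this with three relations. First, $\Pi_1/\Pi_2$ takes the value $-1$ at each $\xi_i$. Multiplying over $i$ and using \eqref{Pi}, we get
$$2\langle\K_q\rangle-2\langle\K_p\rangle+\pi_q-\pi_p+\big(e'+sN(k-1)\big)\theta=0 .$$
Second, the leading coefficient of \eqref{Pi} at $w=0$ shows that $\delta\log\prod_i p_iq_i\equiv0$. As $p_i=\xi_i^sq_i$, we obtain $\delta\log\prod_i q_i\equiv-s\theta/2$. Hence
$$\delta\log\mathsf P\equiv2\langle\K_0\rangle+2\langle\K_+\rangle+2\langle\K_-\rangle-2\langle\K_q\rangle+\pi_p+(s+\sigma-1)m\,\theta .$$
Third, the top coefficient of \eqref{WH} gives $\theta\equiv-\delta\log\R$.

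In both rows of the table,
$$3e-2m+e'+sN(k-1)=(s+\sigma-1)m+\tfrac12(4r-3+|s|).$$
Adding the first relation to \eqref{six} therefore yields
$$6\,\delta F_2\equiv\delta\log\mathsf P+\tfrac34\,\delta\log\W+\tfrac12(3-4r-|s|)\,\delta\log\R .$$
Both sides are power series in $t$, so $\delta\log t_N$ does not occur in their difference. By \eqref{F12} and Theorem \ref{t1}, there are constants $\kappa_1,\kappa_2$ such that
\begin{equation}\label{almost}
A_4^{12}=\U^{\kappa_1}\V^{\kappa_2}\cdot\Big(\frac\V\U\Big)^{r(r-2)}\Big(\frac\W\U\Big)^2\R^{\,3-4r-|s|}\,\mathsf P^2 .
\end{equation}

\subsection{Proof of Theorem \ref{t2}}\label{last}
We show that $\kappa_1=\kappa_2=0$ by comparing the coefficients of $t_1$ and $t_2$. Take $\alpha=s[\mathcal O_S]$. Clearly $[t_1]\log A_4=0$. On the $\mathbb P^1$-bundle $S^{[(2)]}\to S$, we have $\mathcal O^{[2]}=\mathcal O+\mathcal O(1)$, where $\mathcal O(1)$ is the universal quotient of $\Omega_S$. So
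$$\int_{S^{[(2)]}}s(\alpha^{[2]})=\binom{r+1}3\big(2K_S^2-12\chi(\mathcal O_S)\big),\qquad [t_2]\log A_4=\binom{r+1}3 .$$

The $(i,j)$ factor of $\mathsf P$ is a power series in $\xi_i^\sigma,\xi_j^\sigma$ which equals $1$ when either variable is $0$. Hence the double product has no linear term. Next, $\sum_i\log(1-p_i/w)$ is the polar part at $0$ of the logarithm of \eqref{ratio}. Its coefficient of $t_j$ is the polar part of
$$\sum_{w'}\frac{x^{(j)}(w)-x^{(j)}(w')}{w'-w}=\frac{B_j(w)}2\Big(|s|+\frac s{1-rw}\Big)+O(1).$$
Here $w'$ runs over the rest of the fiber, and we used $\sum_{w'}(w-w')^{-1}=Q''(w)/2Q'(w)$ for the polynomial $Q$ defining the fiber. Evaluating the polar part at $w=c$ gives
$$[t_j]\log\mathsf P^2=\sum_{i=1}^j\binom{rj-i}{j-i}r^i\,(|s|+si).$$
With \eqref{linR}, we obtain the following linear terms.
$$\begin{array}{c|cccc}
&\log(\V/\U)&\log(\W/\U)&\log\R&\log(\mathsf P^2\R^{-|s|})\\\hline
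t_1&1&r^2&r&sr\\
t_2&2r&2r^2(2r-1)&r(3r-1)&sr(4r-1)
\end{array}$$
The combination of the columns with coefficients $r(r-2)$, $2$, $3-4r$, $1$ is $0$ in the first row and $12\binom{r+1}3$ in the second. Thus $\kappa_1\log\U+\kappa_2\log\V$ has no $t_1$ or $t_2$ term. This linear system has determinant $r\ne0$, so $\kappa_1=\kappa_2=0$ in \eqref{almost}.

Together with Section \ref{sA3}, this proves the theorem for $s\ne0,-1$ and $N\ge3$. Roots with $\xi_i^\sigma=0$ do not affect $\R$ or $\mathsf P$, so smaller $N$ follow by specialization.

For $s=0$ and $s=-1$, Proposition \ref{p2} reads $v=Y$ and $v=Y(1-v)$ respectively. Hence $F_1=F_2=0$. Also $A_2=1$ by Theorem \ref{t1}. Equation \eqref{F12} gives $A_4=1$ in both cases, and $A_3=1$ for $s=-1$.

It remains to find $A_3$ for $s=0$. For $s\ge0$, each $t$-coefficient of $\log D$ is a fixed combination, with coefficients polynomial in $s$, of products of the functions
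$$\frac1{1-\xi},\qquad\frac{\xi^{-s}}{1-\xi},\qquad\frac\xi{1-\xi},\qquad\frac{\xi^{1+s}}{1-\xi}.$$
Such a product has the form $\xi^{i+js}(1-\xi)^{-M}$ with $0\le i\le M$. Moreover, $j>0$ forces $i>0$, and $j<0$ forces $i<M$. Its constant term at $\xi=0$ is zero if $j>0$, independent of $s$ if $j=0$, and $\binom{M-1-i-js}{M-1}$ if $j<0$. So the coefficients of $\log D_0$ are polynomial in $s$ for all $s\ge0$, and the identity $A_3^2=D_0/\U^2$ extends to $s=0$. In that case $p=q=1$ and $D=\V$. \qed

\end{document}
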